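\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{defi}[pro]{Definition}
\newtheorem{ques}[pro]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Envelopes and Siu's theorem]{Envelopes and Siu's theorem for pluriharmonic currents on non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the upper level sets of the Lelong numbers of a positive $dd^c$-closed current of bidimension $(1,1)$ are analytic on every compact complex manifold. In any bidimension, we obtain Siu's decomposition for positive plurisubharmonic currents on such manifolds. Both results rest on a local minimum principle for penalized plurisubharmonic envelopes, seen as viscosity supersolutions.
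\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A positive current $T$ is \emph{pluriharmonic} if $dd^cT=0$, and \emph{plurisubharmonic} (psh) if $dd^cT\geq0$. Pluriharmonic currents of bidimension $(1,1)$ provide the obstructions to the existence of K\"ahler metrics \cite{HL83}, and they replace invariant measures for foliations by curves \cite{FS05}.

A positive psh current has a Lelong number $\nu_T(x)$ at every point \cite{Sko82}, which does not depend on the coordinates \cite{AB96}. When $T$ is closed, Siu's theorem \cite{Siu74} says that the sets
$$E_c(T):=\{\nu_T\geq c\},\qquad c>0,$$
are analytic. This is locally false for pluriharmonic currents: take $T=h[Z]$, with $h$ positive and harmonic on a disc $Z$. The problem is whether it holds on compact manifolds.

Dinh and Lawrence \cite{DL03} described the positive psh currents of bidimension $(q,q)$ whose whole support has locally finite $2q$-dimensional measure. Dinh, Nguyen and Nguy\^en \cite{DNN26} recently solved the problem on compact K\"ahler manifolds, in every bidimension. Their proof uses global K\"ahler geometry: Tosatti's duality between the pseudoeffective and movable cones, a theorem of Vigny \cite{Vig09}, and density currents. Our first result removes the K\"ahler assumption in bidimension $(1,1)$.

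\begin{thmA}
Let $T$ be a positive pluriharmonic current of bidimension $(1,1)$ on a compact complex manifold. For every $c>0$, the set $E_c(T)$ is analytic, of dimension at most one.
\end{thmA}

In higher bidimension we describe the top-dimensional part of these sets. Here $T$ only needs to be psh.

\begin{thmB}
Let $T$ be a positive psh current of bidimension $(q,q)$ on a compact complex manifold $X$, with $1\leq q<\dim X$. Then
$$T=\sum_j\lambda_j[Z_j]+R,$$
where the $\lambda_j$ are positive constants, the $Z_j$ form an at most countable family of compact analytic sets of pure dimension $q$, and $R={\bf 1}_{\{\nu_T=0\}}T$. The current $R$ charges no set of $\sigma$-finite Hausdorff measure $\Hc^{2q}$.
\end{thmB}

For $q\geq2$ we do not prove that the lower-dimensional part of $E_c(T)$ is analytic (see Question \ref{ques}).

Compactness enters only through the maximum principle. The main work is the following local statement. Set $T_c:=(1-c/\nu_T)^+\,T$.

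\begin{thmC}
Let $T$ be a positive psh current of bidimension $(q,q)$ on an open set $U\subset\C^n$, and let $c>0$. Let $f$ be a holomorphic map from $U$ to an open set $D\subset\C^q$, which is proper on $\supp T_c$. Then
$$F(z):=\sum_{x\in f^{-1}(z)}(\nu_T(x)-c)^+$$
coincides almost everywhere with a psh function on $D$.
\end{thmC}

The method shares its viewpoint on envelopes and supersolutions with the work of Guedj, Lu and Zeriahi \cite{GLZ19}. Extending an approximation process of Berman \cite{Ber19}, they replace an obstacle by a penalization term, relate envelopes to viscosity supersolutions, and use the stability of supersolutions under taking minima. We consider a penalized envelope for an obstacle carried by $E_c(T)$, and minimize over finite configurations of points in a fibre of $f$. The outcome (Theorem \ref{thm:min}) is a sharp bound for the \emph{sum} of the values of the envelope on a fibre. Testing $T$ against the envelope then gives Theorem C.

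We also obtain the following:
\begin{itemize}
\item on any complex manifold, if $T$ is a positive psh current of bidimension $(1,1)$ which does not charge $\{\nu_T>0\}$, then $E_c(T)$ is locally finite (Theorem \ref{thm:discrete});
\item Sadullaev's algebraicity criterion for curves \cite{Sad83} extends to all compact complex manifolds (Proposition \ref{pro:sad}).
\end{itemize}

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sec:prelim} collects local estimates for psh currents. The envelopes are introduced in Section \ref{sec:env}. The minimum principle and Theorem C are proved in Section \ref{sec:min}, and Theorems B and A in Section \ref{sec:an}. Section \ref{sec:app} contains applications.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=2i\partial\bar\partial$, $\beta=\frac i2\sum dx_j\wedge d\bar x_j$, and $dV$ for Lebesgue measure. In this section $T$ is a positive psh current of bidimension $(q,q)$ on an open set $U\subset\C^n$, with trace measure $\|T\|=T\wedge\beta^q/q!$. We write $\nu=\nu_T$ and $E_c=E_c(T)$.

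\subsection{The rectifiable part}

By \cite{Sko82}, the ratio $q!\,\pi^{-q}r^{-2q}\|T\|(B(x,r))$ decreases to $\nu(x)$ as $r$ decreases to $0$. Hence $\nu$ is upper semicontinuous (usc), and $\|T\|(B(x,r))\leq Cr^{2q}$ locally uniformly. The density theorems of \cite[Chapter 6]{Mat95} show that $\|T\|$ and $\Hc^{2q}$ have the same null sets in $S:=\{\nu>0\}$, and that $E_c$ has locally finite $\Hc^{2q}$ measure. They also show that ${\bf 1}_{\{\nu=0\}}\|T\|$ charges no set of $\sigma$-finite $\Hc^{2q}$ measure.

The next lemma is known (see \cite{DL03}). We include a short proof.

\begin{lem}\label{lem:rect}
The set $S$ is countably $\Hc^{2q}$-rectifiable, almost all its tangent planes are complex, and ${\bf 1}_ST=\nu[S]$.
\end{lem}

\begin{proof}
By Preiss' theorem \cite{Pre87}, a measure whose $2q$-dimensional density exists and is positive and finite almost everywhere is rectifiable. Thus $S$ is rectifiable and ${\bf 1}_S\|T\|=\nu\,\Hc^{2q}|_S$. At almost every $x\in S$, the dilates of $T$ converge to a psh current $T_x=\tau\,\Hc^{2q}|_P$, where $P$ is the tangent plane and $\tau\neq0$ is a constant positive $(q,q)$-vector.

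Let $\ell$ be a real linear form vanishing on $P$. The current $dd^cT_x$ has order zero and is carried by $P$. Hence, for all test forms $\Phi$,
$$0=\langle dd^cT_x,\ell^2\Phi\rangle=2\langle T_x,d\ell\wedge d^c\ell\wedge\Phi\rangle.$$
By the Cauchy--Schwarz inequality, $\tau$ annihilates $\partial\ell\wedge\bar\xi\wedge\Phi$ for every $(1,0)$-form $\xi$ and every strongly positive $\Phi$, hence for every $\Phi$. So $\tau$ is a $(q,q)$-vector of $P\cap iP$. It follows that $P$ is complex and that $T_x=\nu(x)[P]$.
\end{proof}

By the area formula, the function $F$ of Theorem C is therefore locally integrable and represents the current $f_*T_c$.

\subsection{Atoms of slices}

Write $x=(z,w)\in\C^q\times\C^{n-q}$ and set $\sigma:=T\wedge dV(z)$. For normal currents, the link between rectifiability and atoms of slices is classical \cite{AK00}. We need a version in which $dT$ is not assumed to have order zero.

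\begin{lem}\label{lem:atoms}
One has $\sigma=\int\sigma_z\,dV(z)$, where $\sigma_z$ is a measure on the fibre over $z$. For almost every $z$, the equality $\sigma_z(\{x\})=\nu(x)$ holds at all points $x$ of this fibre.
\end{lem}

\begin{proof}
We work in a relatively compact product of balls. Let $\beta_z$ be the Euclidean form of $\C^q$. For a test function $\chi\geq 0$ and a smooth function $\gamma(z)$, we have
\begin{equation}\label{eq:test}
\Big\langle dd^cT,\frac{\chi\gamma\,\beta_z^{q-1}}{(q-1)!}\Big\rangle=\int\chi\,\Delta\gamma\,d\sigma+O\Big(\int\big(|\nabla\chi||\nabla\gamma|+|\nabla^2\chi||\gamma|\big)\,d\|T\|\Big).
\end{equation}
So the Laplacian of $z_*(\chi\sigma)$ is the sum of a measure and of the divergence of a vector measure, both with compact support. Convolving with the fundamental solution $\Gamma$ of $-\Delta$, we see that $z_*(\chi\sigma)$ is absolutely continuous. This gives the disintegration.

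By Lemma \ref{lem:rect} and the area formula, ${\bf 1}_S\sigma_z=\sum\nu(x)\delta_x$ for almost every $z$. It remains to exclude atoms in $\{\nu=0\}$.

Let $\rho_\e$ be standard radial mollifiers on $\C^q$. For almost every $z_0$, the measures $\rho_\e(z-z_0)\sigma$ converge weakly to $\sigma_{z_0}$, and there is $M$ such that $\|T\|(|z-z_0|<t)\leq Mt^{2q}$ for all $t$. Take a point over such a $z_0$ as the origin. For $\e<r$, set $\gamma=\Gamma*\rho_\e-\Gamma*\rho_r$. This function is supported in $\{|z|\leq r\}$, and
$$\Delta\gamma=\rho_r-\rho_\e,\qquad|\nabla\gamma|\leq C|z|^{1-2q},\qquad0\leq\gamma\leq Cr|z|^{1-2q}.$$
Fix $A\geq1$ and a cut-off function $\vartheta$ in the unit ball with $\vartheta(0)=1$. Apply \eqref{eq:test} with $\chi=\vartheta(w/Ar)$ near $\{|z|\leq r\}$. The left-hand side is non-negative, and $\int_{|z|\leq r}|z|^{1-2q}d\|T\|\leq CMr$. Letting $\e\to0$ we get
$$\sigma_0(\{0\})\leq Cr^{-2q}\|T\|(B(0,2Ar))+CM/A.$$
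If $\nu(0)=0$, we let $r\to0$ and then $A\to\infty$ to obtain $\sigma_0(\{0\})=0$.
\end{proof}

\subsection{Cut-off estimates}

In the rest of this section $q=1$. For a smooth function $u$, define $|du|_T\geq0$ by $du\wedge d^cu\wedge T=|du|_T^2\,\|T\|$.

\begin{lem}\label{lem:cut}
Let $\chi,\eta$ be test functions with values in $[0,1]$, such that $\eta=1$ on $\supp d\chi$. Set $L=\supp\eta$. There is $C=C(T,\chi,\eta)$ such that every smooth function $u\leq0$ satisfies
\begin{equation}\label{eq:cut1}
\int\chi\,dd^cu\wedge T\leq C\int\eta\,(|u|+|du|_T)\,d\|T\|.
\end{equation}
If moreover $dd^cu\geq-\gamma$ on $L$ for a continuous form $\gamma\geq0$, then for all $\delta>0$
\begin{equation}\label{eq:cut2}
\int\eta^2e^{u/\delta}|du|_T^2\,d\|T\|\leq C\delta^2+2\delta\int_L\gamma\wedge T.
\end{equation}
\end{lem}

\begin{proof}
Since $T$ is psh, $\int dd^c(\chi u)\wedge T\leq0$. Expanding gives \eqref{eq:cut1}. Next set $\tilde u=\delta(e^{u/\delta}-1)\in[-\delta,0]$, and let $I$ be the left-hand side of \eqref{eq:cut2}. Then
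$$0\geq\int dd^c(\eta^2\tilde u)\wedge T\geq\frac I\delta-\int_L\gamma\wedge T-C\sqrt I-C\delta,$$
which yields \eqref{eq:cut2}.
\end{proof}

We shall use the regularized maximum $m_\e(a,b)=\frac12(a+b+\varrho(a-b))-\e$, where $\varrho$ is smooth, even and convex, and $\varrho(t)=|t|$ for $|t|\geq\e$. It equals $\max(a,b)-\e$ when $|a-b|\geq\e$. For smooth $u_1,u_2$, setting $\theta=\frac12(1+\varrho'(u_1-u_2))\in[0,1]$, we have
\begin{equation}\label{eq:max}
\begin{gathered}
\max(u_1,u_2)-\e\leq m_\e(u_1,u_2)<\theta u_1+(1-\theta)u_2,\\
dd^cm_\e(u_1,u_2)\geq\theta\,dd^cu_1+(1-\theta)\,dd^cu_2.
\end{gathered}
\end{equation}

\subsection{Counting points}

Assume that $U$ contains the closure of the ball $B=B(0,1/2)$. Set $B'=B(0,1/4)$ and $\mu={\bf 1}_B\|T\|$.

\begin{lem}\label{lem:count}
There is $C=C(T)$ with the following property. If $P$ is holomorphic on $B$, $|P|\leq1$, and $P$ vanishes at $N$ distinct points $x_1,\dots,x_N$ of $E_c\cap B'$, then
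$$cN\leq C\int_0^{CN}\mu(|P|<e^{-s})^{1/2}\,ds.$$
\end{lem}

\begin{proof}
Fix $\chi,\eta$ as in Lemma \ref{lem:cut}, supported in $B$, with $\chi=1$ near $\overline{B'}$ and $L\cap\overline{B'}=\emptyset$. For small $\tau>0$, set
$$\psi=\tfrac14\sum_j\log(|x-x_j|^2+\tau^2),\qquad u=m_\e(\log|P|,\psi).$$
The function $u$ is smooth, psh and negative on $B$. On $B(x_j,\tau)$ we have $\log|P|\leq\log\tau+O(1)$ and $\psi\geq\frac12\log\tau-O(1)$ as $\tau\to0$. So for small $\tau$ these balls are disjoint, and on each of them $dd^cu=dd^c\psi\geq c_0\tau^{-2}\beta$, for a numerical constant $c_0>0$. Since $\|T\|(B(x_j,\tau))\geq c\pi\tau^2$, we get
$$\int\chi\,dd^cu\wedge T\geq\pi c_0\,cN.$$

Set $a(s)=\mu(L\cap\{u<-s\})$. By \eqref{eq:cut2} with $\delta=2^j$, the integral of $\eta|du|_T$ over $\{2^j<|u|\leq2^{j+1}\}$ is at most $C2^ja(2^j)^{1/2}$. Summing over $j\in\mathbb Z$ and using \eqref{eq:cut1}, we find
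$$\int\chi\,dd^cu\wedge T\leq C\int_0^\infty a(s)^{1/2}\,ds.$$
Now $a(s+\e)\leq\mu(|P|<e^{-s})$. Moreover $a(s+\e)=0$ for $s\geq CN$, because $\psi\geq-CN$ on $L$. We conclude by letting $\e\to0$.
\end{proof}

\begin{pro}\label{pro:finite}
For almost every linear form $\ell$, every level set of $\ell$ meets $E_c$ in a locally finite set.
\end{pro}

\begin{proof}
After covering $U$ by countably many balls and rescaling, it suffices to consider $E_c\cap B'$. Since $\mu(B(x,r))\leq Cr^2$, the integral $\iint|x-y|^{-1}d\mu\,d\mu$ is finite. The average of $|\ell(x-y)|^{-1}$ over unit forms $\ell$ is $C|x-y|^{-1}$. Thus $I_\ell=\iint|\ell(x-y)|^{-1}d\mu\,d\mu$ is finite for almost every $\ell$. Then $\mu(|\ell-z_0|<r)^2\leq2rI_\ell$ for all $z_0$ and $r$, and Lemma \ref{lem:count} applied to $P=\ell-z_0$ bounds $N$.
\end{proof}

\section{Envelopes}\label{sec:env}

Let now $B$ be the ball $\{|w|<1/2\}$ of $\C^m$. We work on $\Omega=\C\times B$, with coordinates $x=(z,w)$, and set $\kappa=\frac i2dz\wedge d\bar z$. Thus $dd^c\phi=\Delta\phi\,\kappa$ when $\phi$ only depends on $z$.

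For $\lambda>0$, let $G_\lambda=(1-\Delta/\lambda)^{-1}$ on $\C$. This is the convolution with a probability density, and these densities form an approximate identity as $\lambda\to\infty$. For $\phi\in C_c^\infty(\C)$ we have
\begin{equation}\label{eq:res}
\lambda(G_\lambda\phi-\phi)=\Delta G_\lambda\phi=G_\lambda\Delta\phi\longrightarrow\Delta\phi\quad\text{uniformly.}
\end{equation}

\subsection{Penalized envelopes}

Fix a bounded usc function $h\geq0$ with compact support in $\Omega$.

\begin{defi}
Let $\Sc_\lambda$ be the set of smooth functions $u\leq0$ on $\Omega$ such that
\begin{equation}\label{eq:pen}
dd^cu\geq\lambda(u+h)\,\kappa
\end{equation}
at every point. The penalized envelope is $v_\lambda:=\sup\{u:u\in\Sc_\lambda\}$.
\end{defi}

The right-hand side of \eqref{eq:pen} penalizes the constraint $u\leq-h$, as the exponential term does in \cite{Ber19,GLZ19}. We do not take the usc regularization, since the set $\{v_\lambda<0\}$ will have measure zero in our application. The function $v_\lambda$ is lower semicontinuous (lsc), and $-\sup h\leq v_\lambda\leq0$.

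\begin{pro}\label{pro:basic}
\text{ }

1. There is a uniformly bounded sequence $u_j\in\Sc_\lambda$ converging pointwise to $v_\lambda$, with the following property. If $Q$ is continuous and $Q<v_\lambda$ on a compact set, then $Q<u_j$ on this set for large $j$.

2. Extended by zero, $v_\lambda$ is lsc on $\C\times\overline B$.

3. If $h(z,w)\leq\phi(z)$ with $\phi\in C_c^\infty(\C)$, then $v_\lambda\geq-G_\lambda\phi$.

4. If $\supp h$ meets each fibre $\{z\}\times B$ in a finite set, then $v_\lambda\to0$ locally uniformly on $\Omega\setminus\supp h$ as $\lambda\to\infty$.
\end{pro}

\begin{proof}
By Lindel\"of's theorem, $v_\lambda$ is the supremum of a sequence $u^{(i)}\in\Sc_\lambda$, and we may take $u^{(1)}=-\sup h$. By \eqref{eq:max}, the class $\Sc_\lambda$ is stable under $m_\e$. So there are $u_j\in\Sc_\lambda$ with $u_j\geq\max_{i\leq j}u^{(i)}-1/j$, which proves the first statement.

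The next two statements hold because $\Sc_\lambda$ contains $A(|w|^2-1/4)$ for large $A$, and contains $-G_\lambda\phi$.

For the last one, fix $\e>0$ and $(z_0,w_0)\notin\supp h$. Let $(z_0,w_j)$, $1\leq j\leq l$, be the points of $\supp h$ over $z_0$, and set
$$\psi(w)=\e'\sum_{j=1}^l\log\frac{|w-w_j|^2+\tau^2}2\leq0.$$
Taking $\e'$ small and then $\tau$ small, we get $\psi(w_0)>-\e$ and $\psi(w_j)<-\sup h$. By compactness there is $r>0$ such that $\psi+h\leq0$ when $|z-z_0|\leq r$. The function
$$u=\psi(w)-(\sup h)\,r^{-2}|z-z_0|^2-\e$$
satisfies $u+h\leq-\e$ and $dd^cu\geq-4(\sup h)r^{-2}\kappa$ on $\Omega$. So $u\in\Sc_\lambda$ for all large $\lambda$, and $u>-2\e$ near $(z_0,w_0)$.
\end{proof}

\subsection{The envelope is a supersolution}

A \emph{lower test} for a function $v$ at $x_0$ is a smooth function $Q$ such that $Q\leq v$ near $x_0$, with equality at $x_0$.

\begin{lem}\label{lem:super}
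Assume that $v_\lambda(x_0)<0$ and that $Q$ is a lower test for $v_\lambda$ at $x_0$. Then $dd^cQ-\lambda(v_\lambda+h)\kappa$ is not positive definite at $x_0$.
\end{lem}

\begin{proof}
Suppose that it is. Set $Q'=Q+\delta(r^2/2-|x-x_0|^2)$. Since $h$ is usc, for small $\delta$ and $r$ the function $Q'$ is negative and satisfies \eqref{eq:pen} near $\overline B(x_0,r)$. On the sphere $\partial B(x_0,r)$ we have $Q'<v_\lambda$, so $Q'<u$ there for some $u\in\Sc_\lambda$, by Proposition \ref{pro:basic}. For small $\e$, the function equal to $m_\e(u,Q')$ in the ball and to $u-\e$ outside belongs to $\Sc_\lambda$. It exceeds $v_\lambda$ at $x_0$, a contradiction.
\end{proof}

\section{The minimum principle}\label{sec:min}

\subsection{Sums along the fibres}

We first show that supersolutions can be added over the base variable $z$. This is in the spirit of S\l odkowski's theorem on sums of $q$-psh functions \cite{Slo84}. We write $v=v_\lambda$.

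\begin{lem}\label{lem:sum}
Let $x_i=(z^0,w_i^0)$, $1\leq i\leq l$, be points of $\Omega$ where $v<0$. Let $Q(z,w_1,\dots,w_l)$ be a lower test for $\sum_iv(z,w_i)$ at $(z^0,w_1^0,\dots,w_l^0)$. Then
$$dd^cQ-\lambda\sum_i(v+h)(x_i)\,\kappa$$
is not positive definite at this point.
\end{lem}

\begin{proof}
For $y_i=(z_i,w_i)$ in a small closed ball around $x_i$, set
$$\Phi_\tau(y)=Q(z_1,w_1,\dots,w_l)-\sum_i|y_i-x_i|^4-\frac1\tau\sum_i|z_i-z_1|^2.$$
Let $y^\tau$ minimize $\sum v(y_i)-\Phi_\tau(y)$. The minimum is $\leq0$ and $v$ is bounded and lsc, so $y_i^\tau\to x_i$ and $v(y_i^\tau)\to v(x_i)$ as $\tau\to0$.

Let $A_\tau$ be the real Hessian of $\Phi_\tau$ at $y^\tau$. The Crandall--Ishii lemma \cite[Theorem 3.2]{CIL92} provides symmetric matrices $X_i$ with
$$\operatorname{diag}(X_1,\dots,X_l)\geq A_\tau-\tau\,\mathrm{Id},$$
such that each $X_i$ is a limit of Hessians of lower tests for $v$, at points $y\to y_i^\tau$ with $v(y)\to v(y_i^\tau)$.

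For a symmetric matrix $X$, set $X[\xi]=X(\xi,\xi)+X(J\xi,J\xi)$, where $J$ is the complex structure. By Lemma \ref{lem:super} and the upper semicontinuity of $h$, there are nonzero vectors $\xi_i=(a_i,b_i)\in\C\times\C^m$ such that
$$X_i[\xi_i]\leq\lambda(v+h)(y_i^\tau)\,|a_i|^2.$$
If no $a_i$ vanishes, we rescale so that all the $a_i$ equal $1$. Otherwise we keep one $\xi_i$ with $a_i=0$ and replace the other ones by $0$. In both cases the $a_i$ have a common value $a$, and $\xi=(\xi_1,\dots,\xi_l)\neq0$. Normalizing $|\xi|=1$, we obtain
$$A_\tau[\xi]\leq\lambda\sum_i(v+h)(y_i^\tau)\,|a|^2+2\tau.$$
The last term of $\Phi_\tau$ does not contribute to $A_\tau[\xi]$. The lemma follows by letting $\tau\to0$ along a sequence for which $\xi$ converges.
\end{proof}

We now take the minimum of these sums over distinct points of a fibre. The locus where two points collide is analytic, so it can be avoided at an arbitrarily small cost.

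\begin{thm}\label{thm:min}
Set $H(z)=\sum_{w\in B}h(z,w)$. Then for every $z\in\C$,
$$\sum_{w\in B}v_\lambda(z,w)\geq-G_\lambda H(z).$$
\end{thm}

\begin{proof}
Fix an integer $k$ and $\e>0$. Set $\delta=\exp(-k\sup h/\e)$, and let $H_\delta(z)$ be the maximum of $\sum_ih(z,w_i)$ over the families of at most $k$ points with mutual distances $\geq\delta$. This function is usc with compact support, and $0\leq H_\delta\leq H$. Choose $\tilde H\in C_c^\infty(\C)$ with $\tilde H\geq H_\delta$, and set
$$\psi=G_\lambda\tilde H+\e(|z|^2+4/\lambda),\qquad\text{so that}\qquad\Delta\psi\leq\lambda(\psi-\tilde H).$$
For $0\leq l\leq k$, consider on $\C\times\overline B^{\,l}$ the lsc function
$$\Psi_l=\psi(z)+\sum_{i=1}^lv(z,w_i)-\e p_l,\qquad p_l=\sum_{i<j}\log|w_i-w_j|+\sum_i(|w_i|^2-1).$$
Every term of $p_l$ is non-positive, and $\Psi_l\to+\infty$ as $z\to\infty$.

We claim that $\Psi_l\geq0$ for all $l\leq k$. If not, choose $l$ and a point at which the least value of all these functions is attained. Then $l\geq1$, since $\psi>0$. Deleting a point $w_i$ with $v(z,w_i)=0$ would give a smaller value, so $v(z,w_i)<0$ and $w_i\in B$ for all $i$. Since $\Psi_l<0$, we also have $|w_i-w_j|\geq\delta$ for $i\neq j$. Hence $\sum h(z,w_i)\leq\tilde H(z)$.

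Up to a constant, $Q=\e p_l-\psi$ is a lower test for $\sum v(z,w_i)$ at this point, and
$$dd^cQ-\lambda\sum_i(v+h)(z,w_i)\,\kappa\geq\e\,dd^cp_l-\lambda\Big(\psi(z)+\sum_iv(z,w_i)\Big)\kappa.$$
The right-hand side is positive definite, because $p_l$ is strictly psh in the $w_i$ and $\psi+\sum v\leq\Psi_l<0$. This contradicts Lemma \ref{lem:sum} and proves the claim.

We conclude by letting $\tilde H$ decrease to $H_\delta$, then $\e\to0$, and finally $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem C}

We push $T$ forward by the embedding $x\mapsto(f(x),x)$ of $U$ in $D\times U$. This preserves Lelong numbers \cite{AB96}. We can thus assume that $U\subset\C^q\times\C^m$, with $m\geq1$, and that $f(z,w)=z$. We have to show that $dd^cF\geq0$ in the sense of currents.

\smallskip
\emph{Step 1. The model case.}
Assume that $q=1$, that $U=D\times B$ for a disc $D$, and that $T$ is defined near $\overline U$. Assume also that $E_c\cap U$ is contained in $D\times\frac12B$ and has finite fibres. We extend $F$ by zero outside $D$.

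Fix $0\leq\phi\in C_c^\infty(D)$. The set $K=E_c\cap(\supp\phi\times B)$ is compact. We apply the previous results to $h=\phi(z){\bf 1}_K$, and set $g=-v_\lambda\geq0$. Below, $\sum$ denotes the sum over the fibre of $z$. The function $H=\sum h$ is integrable, since $\Hc^2(K)<\infty$. Theorem \ref{thm:min} thus gives
\begin{equation}\label{eq:count}
\int\sum g\,dV\leq\int\sum h\,dV.
\end{equation}
In particular, almost every fibre of $\{g>0\}$ is countable. By Lemma \ref{lem:atoms}, the measure $\sigma=T\wedge\kappa$ therefore equals $\int\sum\nu(x)\delta_x\,dV$ on $U\cap(K\cup\{g>0\})$.

Choose $\chi,\eta$ as in Lemma \ref{lem:cut}, supported in $U$, with $\chi=1$ near $K$ and $L\cap K=\emptyset$. Set
$$\delta=\sup_Lg+\frac1\lambda,\qquad J=\lambda\int_Lg\,d\sigma.$$
By Proposition \ref{pro:basic}, $\delta\to0$ as $\lambda\to\infty$. For large $j$, the approximants $u_j$ satisfy $u_j>-\delta$ on $L$, and $dd^cu_j\geq-\lambda|u_j|\kappa$. We apply \eqref{eq:pen}, \eqref{eq:cut1} and \eqref{eq:cut2} to $u_j$, and let $j\to\infty$. This yields
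$$\lambda\int(h-\chi g)\,d\sigma\leq C\delta+C\sqrt{\delta J},$$
with $C$ independent of $\lambda$. Since $\phi F=\sum(\nu-c)h$, we deduce from \eqref{eq:count} that
\begin{equation}\label{eq:main}
\lambda\int\phi F\,dV\leq\lambda\int\sum(\chi\nu-c)g\,dV+C\delta+C\sqrt{\delta J}.
\end{equation}

The compact set $L'=L\cap(\supp\phi\times B)$ does not meet $E_c$. So $\nu\leq(1-a)c$ on $L'$, for some $a>0$. Set $J'=\lambda\int_{L'}g\,d\sigma$. On $L\setminus L'$ we have $\lambda g\leq\lambda G_\lambda\phi$, which tends to $0$ uniformly by \eqref{eq:res}. Hence $J=J'+o(1)$. Moreover
$$(\chi\nu-c)g\leq-a\nu g\ \text{ on }L',\qquad(\chi\nu-c)g\leq{\bf 1}_U(\nu-c)^+G_\lambda\phi\ \text{ on }\Omega.$$
Inserting this in \eqref{eq:main}, we obtain
$$\int F\cdot\lambda(\phi-G_\lambda\phi)\,dV\leq-aJ'+C\sqrt{\delta J'}+o(1)\leq\frac{C^2\delta}{4a}+o(1).$$
Letting $\lambda\to\infty$ and using \eqref{eq:res}, we get $\int F\Delta\phi\,dV\geq0$.

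\smallskip
\emph{Step 2. The case $q=1$.}
Assume first that the fibres of $z$ meet $E_c$ in locally finite sets. The fibre of $\supp T_c$ over a point $z_0$ is finite. Surround its points by disjoint closed balls $\overline B_j$ of this fibre, containing no other point of $E_c$. If $D_0$ is a small disc around $z_0$, the sets $D_0\times B_j$ cover $z^{-1}(D_0)\cap\supp T_c$, and each of them satisfies the assumptions of Step 1 after rescaling. Summing over $j$, we get $\Delta F\geq0$ on $D_0$.

In general, fix $0\leq\phi\in C_c^\infty(D)$ and a neighbourhood $D'\Subset D$ of $\supp\phi$. Choose an open set $U'\Subset U$ which has the same intersection with $\supp T_c$ as $z^{-1}(D')$. Every linear form $\ell$ close to $z$ is proper on $U'\cap\supp T_c$, over a neighbourhood of $\supp\phi$. By Proposition \ref{pro:finite} and the previous case, almost all these forms satisfy $\int_{U'}dd^c(\phi\circ\ell)\wedge T_c\geq0$. We conclude by letting $\ell\to z$.

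\smallskip
\emph{Step 3. The case $q\geq2$.}
Write $z=(z_1,t)$. The linear coordinates on $\C^q$ being arbitrary, it suffices to prove that $\Delta_{z_1}F\geq0$.

Let $y$ run over the coordinates $z_1,w_1,\dots,w_m$. The trace measure of the current $T\wedge dV(t)$ is the sum of the measures $T\wedge dV(y,t)$. By Lemma \ref{lem:atoms}, we can therefore write
$$T\wedge dV(t)=\int T^t\,dV(t),$$
where $T^t$ is a positive current of bidimension $(1,1)$ on $U$, carried by the fibre over $t$. For test functions $\psi(t)\geq0$ and $\phi(x)\geq0$,
$$\int\psi(t)\,\langle T^t,dd^c\phi\rangle\,dV(t)=\langle dd^cT,\psi\phi\,dV(t)\rangle\geq0.$$
Using a countable dense family of functions $\phi$, we see that almost every $T^t$ is psh.

We now apply Lemma \ref{lem:atoms} to $T$ with the projection $(y,t)$, and to $T^t$ with the projection $y$. By uniqueness of the disintegration, $\nu_{T^t}=\nu_T$ on the whole fibre over almost every $(y,t)$. Almost every such fibre also avoids the $\Hc^{2q}$-null set $\{\nu_T>c\}\setminus\supp T_c$. This holds for each choice of $y$, so the area formula shows that $\supp(T^t)_c\subset\supp T_c$ for almost every $t$. For almost every $t$, the function $F(\cdot,t)$ is thus the one associated with $T^t$ and $z_1$, and Step 2 applies to it. \qed

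\section{Analyticity of the level sets}\label{sec:an}

\subsection{Proof of Theorem B}

Fix a Hermitian metric on $X$. Let $M<\infty$ be the essential supremum of $\nu$ with respect to $\|T\|$. If $M=0$ there is nothing to prove, so we assume that $M>0$. Set $\Sigma=\{\nu=M\}$ and $E=E_{M/2}$. As $c\geq M/2$ increases to $M$, the currents $\Theta_c=T_c/(M-c)$ decrease to $[\Sigma]$, by Lemma \ref{lem:rect}.

Work in a chart centred at a point of $X$. Since $\Hc^{2q+1}(E)=0$, almost every linear subspace of codimension $q$ meets $E$ in a set of zero length \cite{Shi68}, and so contains small spheres disjoint from $E$. By Fubini's theorem, almost every such subspace is also transverse to almost all tangent planes of $S$. We can thus find finitely many coordinate boxes $D\times B$, which are products of balls, and balls $D'\Subset D$, such that:
\begin{itemize}
\item the sets $D'\times B$ cover $X$;
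\item $E\cap(\overline D\times\partial B)=\emptyset$;
\item the projection $z$ to $D$ has nonzero Jacobian almost everywhere on $S$.
\end{itemize}

\smallskip
\emph{Step 1. The current $[\Sigma]$ is nonzero.}
For each $c$, the multiplicity of $\Theta_c$ exceeds $1/2$ on a set of positive measure, in one of the sets $D'\times B$. By Theorem C, $z_*\Theta_c$ is a non-negative psh function on $D$, and it exceeds $1/2$ somewhere in $D'$. The sub-mean value inequality then bounds the mass of $\Theta_c$ from below, independently of $c$.

\smallskip
\emph{Step 2. The current $[\Sigma]$ is the current of integration on an analytic set.}
Fix a box. The function $z_*[\Sigma]$ is a decreasing limit of psh functions, so it is psh and belongs to $W^{1,1}_{loc}$. It takes integer values almost everywhere, hence equals a constant $k$. If $k=0$, then $[\Sigma]$ vanishes in the box. Assume that $k\geq1$, and let $(z,w_i(z))$, $1\leq i\leq k$, be the points of $\Sigma$ over almost every $z$.

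We claim that $\tilde p(z)=\sum_ip(w_i(z))$ is holomorphic on $D'$, for every monomial $p$. Let $e_j$ be a basis vector of $\C^q$, and set $f_t=z+t\,p(w)e_j$. For small $t\in\C$, this map is proper on $E$ over $D'$. As above, $(f_t)_*[\Sigma]$ is a constant integer on $D'$, which equals $k$ by continuity. Thus for $\phi\in C_c^\infty(D')$ and small $t$,
$$\int\sum_i\phi(f_t)\,|1+tD_jp|^2\,dV(z)=k\int\phi\,dV,$$
where $D_jp$ is the derivative of $p$ with respect to $z_j$ along the tangent plane of $\Sigma$. Applying $\partial/\partial t$ at $t=0$, we find that $\partial\tilde p/\partial z_j=\sum_iD_jp$ in the sense of distributions. The right-hand side is in $L^2$, because $\Sigma$ has finite volume. This holds for all $j$ and $\tilde p$ is bounded, so $\tilde p\in W^{1,2}_{loc}$.

On the other hand, $\Sigma$ is rectifiable with complex tangent planes. So $D'$ is, up to a null set, a countable union of measurable sets on each of which the $w_i$ agree with $C^1$ maps having complex linear differentials on that set. Two Sobolev functions which agree on a set have the same gradient almost everywhere on it. Hence $\bar\partial\tilde p=0$, which proves the claim.

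By Newton's identities, the polynomials
$$P_a(z,w)=\prod_{i=1}^ka(w-w_i(z)),\qquad a\text{ a linear form},$$
have holomorphic coefficients. Let $Z$ be their common zero set over $D'$. Given $z\in D'$, choose $z^j\to z$ outside any prescribed null set, such that each $w_i(z^j)$ has a limit $w_i$. Then $P_a(z,w)=\prod a(w-w_i)$, so the fibre of $Z$ over $z$ is $\{w_1,\dots,w_k\}$. Thus $Z$ has finite fibres, and no nonempty open subset of $Z$ projects to a null set. It follows that $Z$ has pure dimension $q$. Since $Z$ and $\Sigma$ agree over almost every $z$, we get $[\Sigma]=[Z]$ in $D'\times B$.

\smallskip
\emph{Conclusion.}
We have shown that ${\bf 1}_{\{\nu=M\}}T=\lambda_1[Z_1]$, where $\lambda_1=M$ and $Z_1$ is a nonempty compact analytic set of pure dimension $q$. The current $T-\lambda_1[Z_1]$ is positive and psh. It does not charge $Z_1$, and has the same Lelong numbers as $T$ outside $Z_1$. We repeat the argument with this current, and so on.

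The volumes of the $Z_j$ are bounded from below by Lelong's inequality, and $\sum\lambda_j[Z_j]\leq T$. So either the process stops, or $\lambda_j\to0$. In both cases ${\bf 1}_ST=\sum\lambda_j[Z_j]$. The assertion on $R$ was recalled in Section \ref{sec:prelim}. \qed

\subsection{Isolated points and proof of Theorem A}

It remains to control the Lelong numbers of $R$ when $q=1$. This is a local matter. The auxiliary polynomials below are taken from an argument of Bishop \cite{Bis63}, also used in \cite{HLW06}.

\begin{thm}\label{thm:discrete}
Let $T$ be a positive psh current of bidimension $(1,1)$ on a complex manifold. If $T$ does not charge $\{\nu_T>0\}$, then $E_c(T)$ is locally finite for all $c>0$.
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{lem:count}, and assume by contradiction that $E_c\cap B'$ is infinite.

By Fubini's theorem, there is a linear form $z$ such that $\mu$ is absolutely continuous with respect to $T\wedge dV(z)$. Since $\Hc^2(S)=0$, Lemma \ref{lem:atoms} gives $\mu=\int\mu_z\,dV(z)$, where the measures $\mu_z$ have no atoms. Two distinct points are separated by almost every linear form. Applying Fubini's theorem to $\int\mu_z\otimes\mu_z\,dV(z)$, we find a linear form $w$ such that $w_*\mu_z$ has no atom for almost every $z$. We normalize so that $|z|,|w|\leq1/2$ on $B$.

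Given integers $k,d\geq1$, set $N=kd$. By a dimension count, there is a nonzero polynomial
$$P=\sum_{j=0}^kp_j(z)w^j,\qquad\deg p_j\leq d,$$
which vanishes at $N$ points of $E_c\cap B'$. We normalize its largest coefficient to have modulus $1/4$, so that $|P|\leq1$ on $B$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:bishop}
c\leq C\int_0^C\mu(|P|<e^{-sN})^{1/2}\,ds.
\end{equation}

If a polynomial $p$ in one variable has degree $\leq l$ and a coefficient of modulus $A$, then
\begin{equation}\label{eq:poly}
|p(\zeta)|\geq3^{-l}A\prod_{|\zeta_i|\leq2}|\zeta-\zeta_i|\qquad\text{for }|\zeta|\leq1,
\end{equation}
where the $\zeta_i$ are its roots. Indeed, $A\leq\prod(1+|\zeta_i|)$ when $p$ is monic.

Fix $s>0$, and let $p_j$ contain the largest coefficient of $P$. By \eqref{eq:poly}, the integral of $\log^+(1/|p_j|)$ over the unit disc is at most $Cd$. So the set $G=\{|z|\leq1:|p_j(z)|<e^{-sN/2}\}$ has area at most $2C/(sk)$.

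For $z\notin G$, we apply \eqref{eq:poly} to $P(z,\cdot)$. When $d$ is large, the set $\{|w|\leq1:|P(z,w)|<e^{-sN}\}$ is covered by $k$ discs of radius $3e^{-sd/2}$. Since $w_*\mu_z$ has no atom, dominated convergence gives
$$\mu(z\notin G,\ |P|<e^{-sN})\longrightarrow0\qquad\text{as }d\to\infty.$$
As $z_*\mu$ is absolutely continuous, it follows that
$$\lim_{k\to\infty}\limsup_{d\to\infty}\mu(|P|<e^{-sN})=0.$$
This holds for every $s>0$, and contradicts \eqref{eq:bishop}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We can assume that the manifold has dimension at least two. By Theorem B, $T=T'+R$, where $T'$ is positive and closed and $R={\bf 1}_{\{\nu_T=0\}}T$. The current $R$ is pluriharmonic and $\nu_R\leq\nu_T$, so Theorem \ref{thm:discrete} shows that $E_\e(R)$ is finite for all $\e>0$. Since $\nu_T=\nu_{T'}+\nu_R$, we have
$$E_c(T)=\bigcap_{0<\e<c}\Big(E_{c-\e}(T')\cup\big(E_\e(R)\cap E_c(T)\big)\Big).$$
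By Siu's theorem \cite{Siu74} for the closed current $T'$, this is an intersection of analytic sets of dimension at most one.
\end{proof}

\section{Further applications}\label{sec:app}

In this section $X$ is a compact complex manifold. A \emph{local variety} is an irreducible analytic subset of an open subset of $X$.

\subsection{Currents charging a local variety}

\begin{pro}\label{pro:charge}
If a positive psh current of bidimension $(q,q)$ on $X$ charges a local variety $A$ of dimension $q$, with $1\leq q<\dim X$, then $A$ is contained in a compact analytic set of dimension $q$.
\end{pro}

\begin{proof}
In Theorem B, the current $R$ does not charge $A$. So $\Hc^{2q}(A\cap Z_j)>0$ for some $j$, and $A\subset Z_j$ by irreducibility.
\end{proof}

For instance, consider a holomorphic foliation by curves on $X$, with arbitrary singularities. A positive pluriharmonic current of bidimension $(1,1)$ can only charge the leaves which lie in compact curves.

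\subsection{A criterion for compact curves}

When $X$ is the projective space, the next statement is the case of curves in Sadullaev's theorem \cite{Sad83}.

\begin{pro}\label{pro:sad}
Let $\omega$ be a Hermitian form on $X$, let $A$ be a local variety of dimension one, and let $K$ be a small closed disc in the regular part of $A$. Then $A$ lies in a compact curve if and only if the envelope
$$V_K=\sup\{u\in C^\infty(X):\omega+dd^cu\geq0,\ u\leq0\text{ on }K\}$$
is locally bounded on $A$.
\end{pro}

\begin{proof}
Suppose that $A$ lies in an irreducible compact curve. On its normalization, the $\omega$-subharmonic functions which are non-positive on a fixed disc are uniformly bounded from above. So $V_K$ is bounded on $A$.

Conversely, assume that $\dim X\geq2$ and that $V_K$ is locally bounded on $A$. The smooth $\omega$-psh functions with $\max_Ku=0$ then form a relatively compact family in $L^1_{loc}$ on a slightly larger disc. Hence there is $C>0$ such that $\int_Kdd^cu\leq C$ for all smooth $\omega$-psh functions $u$.

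On the space of continuous real $(1,1)$-forms, consider the sublinear functional $p(\gamma)=C\inf\{t>0:\gamma\leq t\omega\}$. If $dd^cu\leq t\omega$, then $-u/t$ is $\omega$-psh. Therefore $-\int_Kdd^cu\leq p(dd^cu)$. By the Hahn--Banach theorem, the functional $dd^cu\mapsto-\int_Kdd^cu$ has a linear extension $T'\leq p$. Since $p$ vanishes on non-positive forms, $T'$ is a positive current. The current $T'+{\bf 1}_K[A]$ is positive, pluriharmonic and charges $A$, so Proposition \ref{pro:charge} applies.
\end{proof}

Our method does not reach the strata of dimension less than $q$ when $q\geq2$. The following question has a positive answer on K\"ahler manifolds \cite{DNN26}.

\begin{ques}\label{ques}
Let $T$ be a positive pluriharmonic current of bidimension $(q,q)$ on a compact complex manifold, with $q\geq2$. Are the sets $E_c(T)$ analytic?
\end{ques}

\end{document}
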